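# The rational homotopy groups of Diff(S⁴) grow exponentially

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\pi_q\mathrm{Diff}(S^4)\otimes\mathbb Q$ is nonzero for every odd $q\ge 15$, and that in these degrees its dimension grows at least exponentially. Embedding calculus maps the rational homotopy groups of $B\mathrm{Diff}_\partial(D^4)$ to the homology of Kontsevich's graph complex. We show that the image contains the Lie bracket of the tetrahedron with an arbitrary graph homology class, whether or not that class comes from a disk bundle. The proof applies the light bulb trick to the error term of embedding calculus.

## 1. Introduction and survey of results

### 1.1 The factor that the light bulb theorem does not compute

Manifolds are smooth and oriented, and compact unless they are given as open subsets. We write $\mathrm{Diff}_\partial(U)$ for the group of diffeomorphisms of $U$ that are the identity near the boundary.

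The space level light bulb theorem of Kosanović and Teichner [KT] trades a disk with a dual sphere for a loop of disks of one dimension less. Its basic four-dimensional case is
$$\mathrm{Emb}_\partial(D^2,S^2\times D^2)\simeq\Omega\,\mathrm{Emb}^{\varepsilon}_\partial(D^1,D^4),$$
where the arcs on the right carry a normal vector field. Embedding calculus converges for such arcs. The standard disk on the left has complement $D^4$, so the theorem describes $\mathrm{Diff}_\partial(S^2\times D^2)$ up to one factor, the group $\mathrm{Diff}_\partial(D^4)$. This paper is about that factor.

Watanabe [Wa1] disproved the four-dimensional Smale conjecture by showing that $\pi_kB\mathrm{Diff}_\partial(D^4)\otimes\mathbb Q$ is at least as large as a certain space of trivalent graphs with $2k$ vertices. That space is nonzero for $k=2,5,9$. To our knowledge it is not known to be nonzero infinitely often, and it was open whether $\mathrm{Diff}_\partial(D^4)$ has infinitely many nonzero rational homotopy groups.

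Let $\mathbb L$ be the free Lie algebra over $\mathbb Q$ on generators $\sigma_3,\sigma_5,\sigma_7,\dots$, where $\sigma_w$ has weight $w$. Let $d_w$ be the dimension of its weight $w$ part $\mathbb L_w$.

**Theorem A.** *For every $w\ge4$,*
$$\dim_{\mathbb Q}\ \pi_{2w+1}\mathrm{Diff}_\partial(D^4)\otimes\mathbb Q\ \ge\ d_w .$$
*In particular, this group is nonzero in degree $11$ and in every odd degree $\ge15$. We have $d_w\sim\beta^w/w$, where $\beta=1.3247\ldots$ is the real root of $t^3=t+1$.*

The first lower bounds are as follows.

| degree | 11 | 15 | 17 | 19 | 21 | 23 | 25 | 27 | 29 | 31 | 33 |
|---|---|---|---|---|---|---|---|---|---|---|---|
| dimension at least | 1 | 1 | 1 | 1 | 1 | 2 | 2 | 3 | 3 | 4 | 5 |

**Corollary 1.1.** *For $w\ge 4$, each of the following groups has rank at least $d_w$:*

1. *$\pi_{2w+1}\mathrm{Diff}_\partial(U)$, for every nonempty codimension zero submanifold $U\subseteq S^4$, including $S^4$ itself;*
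2. *$\pi_{2w+2}\mathrm{Emb}_\partial(D^3,D^4)$;*
3. *$\pi_{2w+6}\mathrm{Top}(4)$, where $\mathrm{Top}(4)$ is the group of homeomorphisms of $\mathbb R^4$.*

### 1.2 Brackets in the graph complex

Let $\mathfrak g$ be the homology of Kontsevich's graph complex for dimension four. The complex is spanned by connected graphs with all vertices of valence at least three, oriented by an ordering of the edges. A graph with $v$ vertices and $e$ edges has degree $3e-4v+4$. The differential splits vertices, and insertion of one graph at the vertices of another makes $\mathfrak g$ a graded Lie algebra. Each $\mathfrak g_i$ is finite-dimensional, and $\mathfrak g_6$ is the line spanned by the tetrahedron.

Embedding calculus gives homomorphisms, recalled in Section 2.3,
$$\gamma\colon\pi_qB\mathrm{Diff}_\partial(D^4)\otimes\mathbb Q\longrightarrow\mathfrak g_{q+4},\qquad q\ge2 .$$

A map from $S^j$ to the space of embeddings $\bigsqcup_gS^1\times D^3\hookrightarrow D^4\,\#\,g(S^1\times S^3)$ gives, by fibrewise surgery, a bundle over $S^j$ that is trivial near the boundary. If its fibre is $D^4$, we call the resulting element of $\pi_jB\mathrm{Diff}_\partial(D^4)$ a *surgery class*.

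**Theorem B.** *Let $y\in\pi_jB\mathrm{Diff}_\partial(D^4)$ be a surgery class, where $j\ge2$ and $j\ne3,7$. Then $[x,\gamma(y)]$ lies in the image of $\gamma$ for every $x\in\mathfrak g_i$ with $i\ge7$.*

The point is that $x$ is arbitrary. It is not assumed to come from a smooth bundle. To apply the theorem we need one surgery class with nonzero image, and Watanabe's first example is such a class.

**Theorem C.** *There is a surgery class $y\in\pi_2B\mathrm{Diff}_\partial(D^4)$ such that $\gamma(y)$ is a nonzero multiple of the tetrahedron.*

By theorems of Willwacher and Brown, $\mathfrak g$ contains $\mathbb L$, with $\sigma_3$ the tetrahedron. The classes of Theorem A are the brackets $[x,\sigma_3]$ with $x\in\mathbb L$.

**Remark 1.2.** We do not prove that $\gamma$ is onto. In particular, we do not know whether $\sigma_5$ lies in its image, although $[\sigma_5,\sigma_3]$ does.

## 2. Preliminaries

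### 2.1 Outline

Let $X(U)$ be the error term of embedding calculus, that is, the homotopy fibre of the map from $B\mathrm{Diff}_\partial(U)$ to its approximation. A graph homology class $x$ has an obstruction $\partial x\in\pi_*X(D^4)$, and $x$ lies in the image of $\gamma$ if this obstruction vanishes.

We use just one geometric property of $X$: it does not change when points and circles are removed from $U$ (Section 3). Thus surgery on a circle induces a map of error terms. By the light bulb trick, the piece $D^2\times S^2$ that the surgery glues in has the same error term as a disk.

In Section 4 we close up the disk bundle $y$ to a sphere bundle, and insert $\partial x$ at every point of every fibre. This gives a homology class $\Delta$, which we compute twice. It is the obstruction of $[x,\gamma(y)]$. It is also a sum of one term for each handle of the five-dimensional trace of the surgeries, and each of these terms vanishes. Section 5 proves Theorem C and deduces Theorem A.

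### 2.2 Embedding calculus

All diagrams are homotopy coherent. Let $U$ and $V$ be 4-manifolds with the same boundary, and let $O\subseteq U$ be an open set containing $\partial U$. Let $\mathcal O_k(O)$ be the poset of open subsets of $O$ that are disjoint unions of an open collar of $\partial U$ and at most $k$ open balls. Put
$$T_k\mathrm{Emb}_\partial(O,V)=\operatorname*{holim}_{O'\in\mathcal O_k(O)}\mathrm{Emb}_\partial(O',V).$$
Let $G_k$ be the space of derived automorphisms of the unital little 4-disks operad, truncated at arity $k$. We use the following four results. Each is compatible with the passage from $k+1$ to $k$.

**(E1) Convergence** [We, GW, GK]. The same homotopy limit defines $T_kF$ for any good functor $F$ on such open sets. The functor $T_kF$ is polynomial of degree $\le k$, and $F\simeq T_kF$ if $F$ is polynomial of degree $\le k$. The $r$-th layer of the tower is a space of sections over the configuration space of $r$ points, whose fibres are total homotopy fibres of $r$-cubes of values of $F$. If $O$ is obtained from a collar by attaching handles of index $\le1$, then $\mathrm{Emb}_\partial(O,V)\to T_k\mathrm{Emb}_\partial(O,V)$ is $k$-connected.

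**(E2) Functoriality** [BW13, KK1, KK2]. The space $T_k\mathrm{Emb}_\partial(U,U)$ is a monoid. Let $T_k\mathrm{Diff}_\partial(U)$ be the union of its invertible components. Extension by the identity makes the homomorphism $\mathrm{Diff}_\partial(U)\to T_k\mathrm{Diff}_\partial(U)$ natural on the $\infty$-category of 4-manifolds and codimension zero embeddings. It is also compatible with gluing along boundary components.

**(E3) Change of framing** [BW18, §§5–7; KK2]. Let $U$ be framed. The monoid $T_k\mathrm{Diff}_\partial(U)$ acts on the space of framings that agree with the given one near $\partial U$. Let $\mathcal M_k(U)$ be the base component of the homotopy quotient. We call its points *formal framed manifolds*. Each such point $W$ has an underlying homotopy type $|W|$ relative to the boundary.

Smoothing theory for embedding calculus identifies $W$ with a $k$-truncated configuration category, together with a trivialization of its tangent $G_k$-bundle over $|W|$. One may therefore multiply the trivialization by a null homotopic based map $u\colon|W|/\partial\to G_k$. This gives a formal framed manifold $W\cdot u$, and the operation commutes with gluing.

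**(E4) Alexander trick** [BW18, §8; KK2]. The truncated configuration category of $D^4$ has a contractible space of automorphisms relative to the boundary. Hence $u\mapsto D^4\cdot u$ is an equivalence
$$\Gamma_k:=\Omega_0^4G_k\ \xrightarrow{\ \simeq\ }\ \mathcal M_k(D^4).$$

For $W\in\mathcal M_k(D^4)$ the identification $|W|\simeq D^4$ relative to the boundary is a contractible choice. So (E3) gives a right action of $\Gamma_k$ on $\mathcal M_k(D^4)$, which (E4) identifies with right multiplication.

Suppose that $W=W'\cup D^4$ contains a standard disk. Collapsing $W'$ gives a degree one map $\kappa\colon|W|/\partial\to D^4/\partial$, that is, a point of $\Omega_1^4S^4$. Compatibility with gluing says that
$$W'\cup(D^4\cdot u)=W\cdot(u\circ\kappa).\tag{2.1}$$

### 2.3 Graph homology

For a tower of pointed spaces $Y_k$, let $\widehat Y$ be the homotopy limit of the rationalized universal covers of the base components. This construction is functorial and preserves finite products. It takes maps that are pro-isomorphisms on all $\pi_q$, $q\geq2$, to equivalences.

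**(G1)** [FTW, FW; see also KK1]. For $i\ge2$ the group $\pi_i(G_k)\otimes\mathbb Q$ is finite-dimensional. For $i\ge6$ we have
$$\pi_i\widehat G\cong\lim_k\ \pi_i(G_k)\otimes\mathbb Q\cong\mathfrak g_i,$$
and Samelson products correspond to Lie brackets up to sign.

**(G2)** [Wi, Br]. The part of $\mathfrak g$ represented by graphs with $w$ loops and $2w$ edges lies in degree $2w$. It is the weight $w$ part of the Grothendieck–Teichmüller Lie algebra, which contains $\mathbb L$. Thus $\mathbb L$ is a Lie subalgebra of $\mathfrak g$, with $\mathbb L_w\subseteq\mathfrak g_{2w}$.

The space $\Omega^4SO(4)$ of framings of $D^4$ has finite homotopy groups. So $\pi_qBT_k\mathrm{Diff}_\partial(D^4)\otimes\mathbb Q\cong\pi_{q+4}(G_k)\otimes\mathbb Q$ for $q\ge2$, by (E4). We define $\gamma$ as the limit over $k$ of the maps induced by $\mathrm{Diff}_\partial(D^4)\to T_k\mathrm{Diff}_\partial(D^4)$.

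### 2.4 History

Kontsevich [Ko] associated characteristic classes of disk bundles to graphs. Watanabe [Wa1, Wa2] evaluated the trivalent ones on families modelled on the claspers of Goussarov and Habiro. Botvinnik and Watanabe [BoW23] presented these families as surgeries on framed links, and have since studied graphs of higher valence in high dimensions [BoW26]. Lin and Xie [LX] showed that Kontsevich's classes depend only on formal smooth structures. Irikura [Ir] recently proved infinite-dimensionality results for long embeddings of codimension two.

The error term that we use is a truncated version of the Disc-structure space of Krannich and Kupers [KK1]. They prove that in dimensions at least five it depends only on the tangential 2-type. Proposition 3.1 is the part of their argument that remains available in dimension four. It is a version for towers of the isotopy extension theorem of Knudsen and Kupers [KnK]. The cancellation of a dual sphere by a handle is taken from [KT], and goes back to Cerf [Ce] and Budney–Gabai [BG].

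Inserting one disk bundle at all points of another is an existing idea. It is related to Budney's little cubes actions [Bu], and its relation to the graph bracket has been studied by X. Chen, Koytcheff and Kupers. What is new here is that one of the two inputs may be formal while the output is still smooth. Theorem C is an expected compatibility, which we prove for want of a reference.

## 3. The error term and the light bulb trick

For a 4-manifold $U$ define the pointed space
$$X_k(U)=\operatorname{hofib}\big(B\mathrm{Diff}_\partial(U)\to BT_k\mathrm{Diff}_\partial(U)\big).$$
By (E2), both $X_k$ and $\widehat X$ are functors of $U$.

**Proposition 3.1.** *Let $P$ be a closed tubular neighborhood of a closed submanifold of dimension at most one in the interior of $U$. Put $U'=U\setminus\operatorname{int}P$. Then $X_k(U')\to X_k(U)$ induces pro-isomorphisms on $\pi_q$ for $q\ge2$. In particular, $\widehat X(U')\simeq\widehat X(U)$.*

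*Proof.* Put
$$T_{k,\infty}=\operatorname*{holim}_{O\in\mathcal O_k(U')}\mathrm{Emb}_\partial(O\cup P,U),\qquad T_{k,m}=\operatorname*{holim}_{O\in\mathcal O_k(U')}T_m\mathrm{Emb}_\partial(O\cup P,U).$$
Apply ordinary isotopy extension for each $O$. The poset $\mathcal O_k(U')$ has contractible nerve, so we obtain a map of fibration sequences
$$\begin{array}{ccccc}\mathrm{Diff}_\partial(U')&\to&\mathrm{Diff}_\partial(U)&\to&\mathrm{Emb}(P,U)\\ \downarrow&&\downarrow&&\|\\ T_k\mathrm{Emb}_\partial(U',U')&\to&T_{k,\infty}&\to&\mathrm{Emb}(P,U).\end{array}$$
Thus $\Omega X_k(U')$ is the homotopy fibre of $\mathrm{Diff}_\partial(U)\to T_{k,\infty}$.

The functor $O\mapsto T_m\mathrm{Emb}_\partial(O\cup P,U)$ is polynomial of degree $\le m$. Hence $T_m\mathrm{Emb}_\partial(U,U)\simeq T_{k,m}$ for $k\ge m$. Extension by the identity is the composite
$$T_k\mathrm{Emb}_\partial(U',U')\to T_{k,\infty}\to T_{k,k}\simeq T_k\mathrm{Emb}_\partial(U,U).$$
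It therefore suffices to show that the maps $T_{k,\infty}\to T_{k,k}$ are pro-isomorphisms on homotopy groups.

For $O\in\mathcal O_k(U')$, the manifold $O\cup P$ is built from a collar of $\partial U$ with handles of index $\le1$. So $\mathrm{Emb}_\partial(O\cup P,U)\to T_m\mathrm{Emb}_\partial(O\cup P,U)$ is $m$-connected by (E1). The first $k$ layers of a tower involve cubes of dimension at most $k$ and configuration spaces of dimension at most $4k$. It follows that, for fixed $k$, the connectivity of $T_{k,\infty}\to T_{k,m}$ tends to infinity with $m$.

For fixed $k$ and $q$, and $m$ large, we now have maps
$$\pi_qT_{m,\infty}\to\pi_qT_{m,m}\to\pi_qT_{k,m}\cong\pi_qT_{k,\infty}\to\pi_qT_{k,k}.$$
The composite from $\pi_qT_{m,\infty}$ to $\pi_qT_{k,\infty}$, and the composite from $\pi_qT_{m,m}$ to $\pi_qT_{k,k}$, are the structure maps of the two towers. This is the required pro-isomorphism. ∎

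**Corollary 3.2 (Light bulb trick for the error term).** *Let $P=D^r\times S^{4-r}$ with $r=0,1$ or $2$. Every embedding $D^4\hookrightarrow P$ induces an equivalence $\widehat X(D^4)\simeq\widehat X(P)$.*

*Proof.* Both $P$ and the embedded disk are complements in $S^4$ of tubular neighborhoods of submanifolds of dimension at most one. Apply Proposition 3.1 to each. ∎

For $r=2$ the inclusion $P\subset S^4$ attaches a 3-handle to the dual sphere of $D^2\times\{pt\}$, as in [KT], and then a 4-handle.

## 4. Inserting a disk at every point

Fix $x\in\mathfrak g_{n+4}$ with $n\ge3$, and represent it by a point of $\Omega^n\widehat\Gamma\simeq\Omega^n\widehat{\mathcal M}(D^4)$. Put
$$L(U)=\Omega^{n-1}\widehat X(U).$$
For framed $U$, forgetting the framing and applying the connecting map gives a natural loop map
$$\partial\colon\Omega^n\widehat{\mathcal M}(U)\to L(U).$$
Let $z=\partial x\in L(D^4)$.

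### 4.1 The class Δ

Let $\mathrm{Fr}(U)\simeq\mathrm{Emb}^+(D^4,U)$ be the oriented frame bundle. Pushing $z$ forward along an embedding gives a natural map $\mathrm{Fr}(U)\to L(U)$. We extend it to the oriented frame bundle of $TU\oplus\mathbb R$,
$$\mathrm{Fr}^5(U)=\mathrm{Fr}(U)\times_{SO(4)}SO(5).$$

The inclusion of a hemisphere gives an $SO(4)$-equivariant equivalence $L(D^4)\simeq L(S^4)$, by Corollary 3.2. The group $SO(5)$ acts on $L(S^4)$, and the orbit map $SO(5)\to L(S^4)$ of $z$ is $SO(4)$-equivariant. The extension is the natural composite
$$a_U\colon\ \mathrm{Fr}^5(U)\to\mathrm{Fr}(U)\times_{SO(4)}L(S^4)\simeq\mathrm{Fr}(U)\times_{SO(4)}L(D^4)\to L(U).$$

Let $B=S^j$ with $j\ge2$ and $j\neq3,7$. Let $E\to B$ be a $D^4$-bundle that is trivialized near the boundary. Gluing a disk to every fibre gives an $S^4$-bundle $\Sigma\to B$. This disk, together with the trivialized collar, is a fixed disk $D_{\rm out}\subset\Sigma_b$ in each fibre. By Corollary 3.2 its inclusion gives a trivialization
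$$L:=L(D_{\rm out})\xrightarrow{\ \simeq\ }L(\Sigma_b),\qquad b\in B.\tag{4.1}$$

Suppose that $\Sigma$ has a *stable framing*, meaning a section of the fibrewise bundle $\mathrm{Fr}^5(\Sigma)\to\Sigma$. Composing it with the maps $a_{\Sigma_b}$ and with (4.1) gives a map $\Sigma\to L$. Define
$$\Delta\in H_{j+4}(L;\mathbb Q)$$
as the image of the fundamental class of $\Sigma$.

This does not depend on the stable framing. Two stable framings differ by a map $\Sigma\to SO(5)$. The rational cohomology ring of $SO(5)$ is generated in degrees $3$ and $7$, where that of $\Sigma$ vanishes. So the two sections represent the same rational homology class in $\mathrm{Fr}^5(\Sigma)$.

### 4.2 Vanishing for surgery classes

**Proposition 4.1.** *If $E$ represents a surgery class, then $\Sigma$ has a stable framing and $\Delta=0$.*

*Proof.* The bundle $\Sigma$ is the fibrewise boundary of a bundle $Z\to B$ of five-dimensional handlebodies. Each $Z_b$ has one 0-handle, $g$ handles of index one attached independently of $b$, and $g$ handles of index two attached along the given family of framed circles. All attaching regions avoid $D_{\rm out}$.

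The space $Z_b$ is homotopy equivalent to a 2-complex of Euler characteristic one, and $\pi_1Z_b\cong\pi_1\Sigma_b=1$. Thus $Z_b$ is contractible. The inclusion of $B\times D^5$ as the 0-handle is then a homotopy equivalence, so the vertical tangent bundle of $Z$ is trivial. Choose a trivialization.

Let $U_0=S^4$, $U_1=\#_g(S^1\times S^3)$ and $U_2=\Sigma_b$ be the boundaries after attaching the handles of index at most $0$, $1$ and $2$. Let $Q_r\subset U_{r-1}$ be the complement of the open attaching regions of the $r$-handles. Over each $b$ we have a diagram of codimension zero embeddings
$$U_0\leftarrow Q_1\to U_1\leftarrow Q_2\to U_2.\tag{4.2}$$
Let $Y\to B$ be its fibrewise homotopy colimit. The trivialization chosen on $Z$ gives stable framings of all terms of (4.2), compatible with the arrows.

After applying $L$, the two arrows that point left are equivalences, by Proposition 3.1. The homotopy colimit of $L$ over (4.2) is therefore equivalent to $L(\Sigma_b)$, and hence to $L$ by (4.1). Naturality of $a$ gives a map
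$$F\colon Y\to L$$
whose restriction to $\Sigma$ defines $\Delta$.

Let $h=D^r\times D^{5-r}$ be a handle with $r=1$ or $2$. Put $A_h=S^{r-1}\times D^{5-r}$ and $P_h=D^r\times S^{4-r}$, and let $K_h\subset Q_r$ be a collar of their common boundary. Write $A_h^+=A_h\cup K_h$ and $P_h^+=P_h\cup K_h$. The diagram
$$A_h^+\leftarrow K_h\to P_h^+\tag{4.3}$$
does not depend on $b$, and it maps to (4.2) for every $b$. Its homotopy colimit is the sphere $\partial h$. For the 0-handle, use the single manifold $P_h^+=U_0$ in place of (4.3).

Each surgery changes the fundamental class by the boundary of its handle. So, with the boundary orientations,
$$[\Sigma]=\sum_h\,[B\times\partial h]\quad\text{in }H_{j+4}(Y;\mathbb Q).$$
We show that $F_*$ kills each summand.

By Proposition 3.1, $L(K_h)\to L(A_h^+)$ is an equivalence. So the restriction of $F$ to $B\times\partial h$ factors as
$$B\times\partial h\xrightarrow{\ f_h\ }B\times L(P_h^+)\xrightarrow{\ \ell_h\ }L .$$

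The map $f_h$ depends on $b$ only through the stable framing. As in Section 4.1, changing the stable framing on $B\times\partial h$ does not change the rational homology class. We may thus use a framing that is independent of $b$, and we get $(f_h)_*[B\times\partial h]=[B]\times\omega_h$ for some $\omega_h\in H_4(L(P_h^+);\mathbb Q)$.

It remains to show that $\ell_h$ is homotopic to a map independent of $b$, since such a map kills $[B]\times\omega_h$. By Corollary 3.2 it suffices to check this after restricting to $L(D)$, for a fixed disk $D\subset P_h^+$.

If $r=0$ or $1$, then $D$ is a fixed disk in the fixed connected manifold $U_r$. It is isotopic there to a disk in $D_{\rm out}$, by an isotopy independent of $b$. The map from $L(D_{\rm out})$ through (4.2) to $L$ is the identity, because $D_{\rm out}$ lies in every term of (4.2). This proves the claim in these cases.

If $r=2$, then $D$ gives a section over $B$ of the bundle with fibres $\mathrm{Fr}(\Sigma_b)\simeq SO(5)$. It differs from the section given by a disk in $D_{\rm out}$ by an element of $\pi_jSO(5)$. This group is finite since $j\ne3,7$. The element therefore vanishes in the homotopy groups of the mapping space from $L(D)$ to the rational loop space $L$, and the claim follows again. ∎

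### 4.3 The class Δ is a bracket

Suppose now that $E$ has a vertical framing that is standard near the boundary. By (E4) it gives a based map $y\colon B\to\widehat\Gamma$, whose class in $\pi_j\widehat\Gamma=\mathfrak g_{j+4}$ is $\gamma(E)$. Regard $[x,\gamma(E)]\in\mathfrak g_{n+j+8}$ as an element of $\pi_{j+4}\Omega^n\widehat\Gamma$.

**Proposition 4.2.** *Up to sign and translation to the component of $z$, the class $\Delta$ is the Hurewicz image of $\partial[x,\gamma(E)]\in\pi_{j+4}L$.*

*Proof.* Let $D(r)\subset\mathbb R^4$ be the disk of radius $r$. Take the fibre of $E$ to be $D(4)$, with the bundle and its framing trivialized over the shell
$$R=D(4)\setminus\operatorname{int}D(1).$$
Thus $R\subset D_{\rm out}$. For $1\le r\le4$, let $E(r)\subset E$ be the subbundle bounded by the sphere of radius $r$. As formal framed manifolds, $E_b(1)=D(1)\cdot y_b$. We extend $y_b$ by the unit over $R$.

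For $p\in D(2)$, let $x_p\in\Omega^n\widehat\Gamma$ be the copy of $x$ supported in the disk of radius $\tfrac12$ around $p$. If $|p|=2$, this disk lies in $R$.

*Step 1: a formal cycle.* A point $p\in E_b(2)$ determines, up to contractible choice, a small framed disk in $E_b$ centred at $p$. Replace this disk by $D^4\cdot x$. We obtain
$$\alpha(b,p)\in\Omega^n_{E_b}\widehat{\mathcal M}(D^4),$$
where the loops are based at $E_b$. For $|p|=2$ we arrange that $\alpha(b,p)=(R\cdot x_p)\cup E_b(1)$.

Gluing in the standard disk $D(1)$ gives an equivalence
$$\Omega^n\widehat{\mathcal M}(R)\xrightarrow{\ \simeq\ }\Omega^n\widehat{\mathcal M}(D(4)).\tag{4.4}$$
Indeed, the corresponding map of smooth framed moduli spaces has as its fibre the contractible space of framed embeddings $D(1)\hookrightarrow D(4)$. The homotopy fibres of the maps from the smooth to the formal moduli spaces are $X_k(R)$ and $X_k(D(4))$, and these agree by Proposition 3.1.

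By (4.4), the family $R\cdot x_p$ with $|p|=2$ extends to a family $c_p\in\Omega^n\widehat{\mathcal M}(R)$ with $p\in D(2)$, such that
$$c_p\cup D(1)\simeq D(4)\cdot x_p$$
relative to $|p|=2$. Put $\beta(b,p)=c_p\cup E_b(1)$. Then $\alpha$ and $\beta$ agree for $|p|=2$, and together they define a fibrewise map on the closed manifold
$$\Sigma'=E(2)\cup\big(B\times D(2)\big).$$

*Step 2: its image represents $\Delta$.* Trivialize the spaces $\Omega^n_{E_b}\widehat{\mathcal M}(D^4)$ by $u\mapsto E_b\cdot u$, for $u\in\Omega^n\widehat\Gamma$. By (2.1), this is homotopic to the trivialization given by insertion into a fixed small disk in $R$. So $\partial$ carries it to (4.1).

Give $\Sigma$ the stable framing that is the given framing on $E(2)$, and is independent of $b$ on the complementary disk. On $E(2)$, the map that defines $\Delta$ is then $\partial\alpha$. On the complementary disk it factors through $L(D_{\rm out})$ and is independent of $b$.

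The map $\partial\beta$ also factors through $L(R)\to L(D_{\rm out})$, is independent of $b$ there, and has the same boundary values. So the cycle defining $\Delta$ differs from $\partial(\alpha\cup\beta)$ by a map $B\times S^4\to L$ that factors through $S^4$. Such a map is zero on $H_{j+4}$. Hence $\partial(\alpha\cup\beta)$ represents $\Delta$.

*Step 3: it is a commutator.* Choose a fibre homotopy equivalence $E(2)\simeq B\times D(2)$ relative to the boundary. By (2.1), in $\widehat\Gamma$ we have
$$\alpha(b,p)=y_b\cdot(x\circ\kappa),\qquad\beta(b,p)=x_p\cdot(y_b\circ\kappa').$$
Here $\kappa$ is a family of collapse maps parametrized by $B\times D(2)$. The family $\kappa'$ is parametrized by $S^n\times D(2)$, where $S^n$ is the loop coordinate. Both are standard for $|p|=2$, and $\kappa'$ is also standard over the base point of $S^n$.

The rationalization of $\Omega^4_1S^4$ is $K(\mathbb Q,3)$, and the relative cohomology of each parameter space vanishes in degree $3$. So we may replace both families by the standard ones, relative to these subspaces. This gives
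$$\alpha(b,p)=y_bx_p,\qquad\beta(b,p)=x_py_b .$$
For $|p|=2$ the two expressions are identified because $x_p$ and $y_b$ have disjoint supports.

In the trivialization of Step 2, the cycle is therefore $x_p$ on one half of $\Sigma'$ and $y_b^{-1}x_py_b$ on the other. Multiply it pointwise on the left by $x_p^{-1}$. This factor depends only on $p\in D(2)$, so it is homotopic to a constant, and the multiplication only translates the cycle to another component.

The resulting map is the unit on the first half. On the second half it is the commutator $x_p^{-1}y_b^{-1}x_py_b$, which is the unit if $|p|=2$ or if $b$ is the base point. So it factors through the degree one collapse $\Sigma'\to S^{j+4}$.

The adjoint of this map sends $(s,p,b,v)\in S^n\times D(2)\times B\times D(4)$ to the commutator of
$$x(s)\big(2(v-p)\big)\quad\text{and}\quad y_b(v)$$
in $\widehat G$. The substitution $(p,v)\mapsto(2(v-p),v)$ induces a map $S^4\wedge S^4\to S^4\wedge S^4$ of degree $\pm1$. The adjoint therefore represents the Samelson product of $x$ and $y$, up to sign. By (G1) this is $\pm[x,\gamma(E)]$. ∎

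### 4.4 Proof of Theorem B

A multiple of a surgery class is a surgery class: pull the family of circles back along a self-map of $S^j$. The obstruction to framing $E$ relative to its boundary lies in the finite group $\pi_{j+3}SO(4)$. After passing to a multiple, we may thus apply both Proposition 4.1 and Proposition 4.2.

They show that $\partial[x,\gamma(y)]$ has zero Hurewicz image. The rational Hurewicz homomorphism of a loop space is injective, so $\partial[x,\gamma(y)]=0$.

Put $q=n+j+4$. The space $\mathfrak g_{q+4}$ is finite-dimensional, so by (G1) it injects into $\pi_qBT_k\mathrm{Diff}_\partial(D^4)\otimes\mathbb Q$ for some $k$. Consider the exact sequence
$$\pi_qB\mathrm{Diff}_\partial(D^4)\otimes\mathbb Q\to\pi_qBT_k\mathrm{Diff}_\partial(D^4)\otimes\mathbb Q\to\pi_{q-1}X_k(D^4)\otimes\mathbb Q .$$
The image of $[x,\gamma(y)]$ in the middle group maps to zero on the right. So it comes from some $y'$ on the left. By the choice of $k$, we have $\gamma(y')=[x,\gamma(y)]$. ∎

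## 5. The tetrahedron, and the proof of Theorem A

Let $E\to B=S^2$ be a framed $D^4$-bundle. Extend its fibres to copies of $\mathbb R^4$ that are standard outside the unit disk. Let $C_r[E]$ be the fibrewise Fulton–MacPherson compactification of the space of $r$ ordered points. Its faces record collisions and escapes to infinity.

The framing defines a direction map $\phi\colon\partial C_2[E]\to S^3$. A *propagator* is a closed 3-form $\omega$ on $C_2[E]$ that is invariant under exchanging the two points and restricts to $\phi^*\mathrm{vol}$ on the boundary. The Kontsevich number of the tetrahedron is
$$I(E)=\int_{C_4[E]}\ \prod_{1\le s<t\le4}\omega_{st},$$
where $\omega_{st}$ is the pullback of $\omega$ by the points $s$ and $t$. It is independent of $\omega$, and additive on homotopy classes of framed bundles.

**Theorem 5.1** (Watanabe [Wa1, Wa2]; Botvinnik–Watanabe [BoW23]). *There is a framed $D^4$-bundle $E\to S^2$ with $I(E)\ne0$ that represents a surgery class.*

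The nonvanishing is Watanabe's theorem for the tetrahedron. In [BoW23] the bundle is obtained by fibrewise surgery on a family of framed Hopf links $S^1\sqcup S^2\subset D^4$ in which the 2-sphere is constant. Surgery on this unknotted 2-sphere gives $D^4\#(S^1\times S^3)$, so the bundle represents a surgery class in our sense.

**Proposition 5.2.** *If a framed bundle $E\to S^2$ is trivial in $\pi_2\mathcal M_4(D^4)$, then $I(E)=0$.*

*Proof.* First, the 18-form $\prod\omega_{st}$ vanishes on every face of $C_4[E]$. There are three cases.

- If two or three points collide, two edges that join them to a remaining point carry the same form of odd degree. The product is zero.
- If a point escapes to infinity while at least two points stay finite, the edges from it to two of these again carry the same form.
- On the remaining faces all four points collide, or at least three escape. The product is then pulled back from a space of configurations in $\mathbb R^4$ modulo scaling, of dimension at most $15$.

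So $I(E)$ is the value of a class in $H^{18}(C_4[E],\partial C_4[E];\mathbb R)$. This argument uses only that $\omega$ is symmetric and has the boundary values given by some framing.

The hypothesis gives a section over $B$ of the fibration with fibres $T_4\mathrm{Emb}_\partial(D^4,E_b)$, together with a homotopy from the pulled back framing to the standard one. Explicitly, for each chain $O_0\subset\dots\subset O_q$ in $\mathcal O_4(D^4)$ we have a family of embeddings $O_0\hookrightarrow E_b$ parametrized by $B\times\Delta^q$. These families are compatible with face maps, and we may take them smooth.

Extend each $O$ by the complement of the disk, and let $C_r[O]\subset C_r[\mathbb R^4]$ be the open set of configurations located in it. For $r\le4$ put
$$\widetilde C_r=\operatorname*{hocolim}_{O\in\mathcal O_4(D^4)}C_r[O].$$
The sets $C_r[O]$ that contain a given configuration form a nonempty cofiltered poset. Hence $\widetilde C_r\to C_r[\mathbb R^4]$ is a weak equivalence, and so are its restrictions over open subsets and over the boundary [Lu, A.3.1]. We write $\partial\widetilde C_r$ for the part over the boundary.

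The embeddings induce maps
$$f_r\colon B\times\widetilde C_r\to C_r[E].$$
These preserve faces and commute strictly with forgetting points. Over configurations that lie entirely outside the disk, $f_4$ is the projection above. So $f_4$ has degree one as a map of pairs, and it suffices to show that the pullback of our relative class is zero.

We use simplicial differential forms on the homotopy colimits [Du]. On $B\times\widetilde C_2$ we have two symmetric closed 3-forms. One is $f_2^*\omega$. The other is the standard propagator $\omega^0$, pulled back from $C_2[\mathbb R^4]$. The homotopy of framings joins their boundary values.

These data extend to a closed form on $[0,1]\times B\times\widetilde C_2$. The obstruction lies in
$$H^3\big(B\times C_2[\mathbb R^4],\,B\times\partial C_2[\mathbb R^4];\mathbb R\big),$$
which is zero because the relative cohomology of $C_2[\mathbb R^4]$ is concentrated in degrees $5$ and $8$. By averaging, we may take the extension symmetric.

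By the first paragraph, the product of its six pullbacks vanishes on $[0,1]\times B\times\partial\widetilde C_4$. So $\prod f_4^*\omega_{st}$ and $\prod\omega^0_{st}$ define the same relative class. The second product is an 18-form pulled back from the 16-dimensional manifold $C_4[\mathbb R^4]$, and is therefore zero. ∎

**Proof of Theorem C.** Let $y$ be the class of the bundle in Theorem 5.1. If $\gamma(y)=0$, then a nonzero multiple of this framed bundle is trivial in $\pi_2\mathcal M_4(D^4)$. Proposition 5.2 and additivity would give $I(E)=0$, a contradiction. So $\gamma(y)$ is a nonzero element of $\mathfrak g_6$, which is spanned by the tetrahedron. ∎

**Proof of Theorem A.** By Theorem C and (G2), there is a surgery class $y\in\pi_2B\mathrm{Diff}_\partial(D^4)$ with $\gamma(y)$ a nonzero multiple of $\sigma_3$. For $w\ge4$ we have $\mathbb L_w\subseteq\mathfrak g_{2w}$ with $2w\ge8$. So by Theorem B the image of
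$$\gamma\colon\pi_{2w+2}B\mathrm{Diff}_\partial(D^4)\otimes\mathbb Q\to\mathfrak g_{2w+6}$$
contains $[\mathbb L_w,\sigma_3]$.

The centralizer of a free generator of a free Lie algebra is the line it spans. Hence $[\mathbb L_w,\sigma_3]$ has dimension $d_w$, which proves the inequality.

The space $\mathbb L_w$ contains $\sigma_w$ for odd $w\ge3$, and $[\sigma_3,\sigma_{w-3}]\neq0$ for even $w\ge8$. So $d_w>0$ for $w=5$ and for all $w\ge7$. Finally, the Poincaré–Birkhoff–Witt theorem gives
$$\prod_w(1-t^w)^{-d_w}=\frac{1}{1-t^3-t^5-\cdots}=\frac{1-t^2}{1-t^2-t^3}.$$
Taking logarithms and applying Möbius inversion yields $d_w\sim\beta^w/w$. ∎

**Proof of Corollary 1.1.** For (1), the map $\mathrm{Diff}_\partial(D^4)\to\mathrm{Diff}(S^4)$ is injective on homotopy groups, because $\mathrm{Diff}(S^4)\simeq O(5)\times\mathrm{Diff}_\partial(D^4)$. It factors through $\mathrm{Diff}_\partial(U)$ when the disk is chosen inside $U$.

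Statement (2) follows from Cerf's equivalence $\mathrm{Diff}_\partial(D^4)\simeq\Omega\,\mathrm{Emb}_\partial(D^3,D^4)$ [Ce], which is also a case of the theorem in [KT].

For (3), homeomorphisms act on configuration categories, and $\mathrm{Homeo}_\partial(D^4)$ is contractible. So the map from the moduli space of framed disks to $\Omega^4G_k$ factors through $\Omega^4\mathrm{Top}(4)$ [KK2]. Thus $\gamma$ factors through $\pi_{q+4}\mathrm{Top}(4)\otimes\mathbb Q$, and we have shown that its image has dimension at least $d_w$ for $q=2w+2$. ∎

## References

[BG] R. Budney, D. Gabai, *Knotted 3-balls in $S^4$*, arXiv:1912.09029.

[BoW23] B. Botvinnik, T. Watanabe, *Families of diffeomorphisms and concordances detected by trivalent graphs*, J. Topol. 16 (2023).

[BoW26] B. Botvinnik, T. Watanabe, *Brunnian links and Kontsevich graph complex I*, arXiv:2601.08200.

[Br] F. Brown, *Mixed Tate motives over $\mathbb Z$*, Ann. of Math. 175 (2012).

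[Bu] R. Budney, *Little cubes and long knots*, Topology 46 (2007).

[BW13] P. Boavida de Brito, M. Weiss, *Manifold calculus and homotopy sheaves*, Homology Homotopy Appl. 15 (2013).

[BW18] P. Boavida de Brito, M. Weiss, *Spaces of smooth embeddings and configuration categories*, J. Topol. 11 (2018).

[Ce] J. Cerf, *Sur les difféomorphismes de la sphère de dimension trois ($\Gamma_4=0$)*, Lecture Notes in Math. 53, Springer, 1968, Appendix.

[Du] J. Dupont, *Simplicial de Rham cohomology and characteristic classes of flat bundles*, Topology 15 (1976).

[FTW] B. Fresse, V. Turchin, T. Willwacher, *The rational homotopy of mapping spaces of $E_n$ operads*, arXiv:1703.06123.

[FW] B. Fresse, T. Willwacher, *Mapping spaces for dg Hopf cooperads and homotopy automorphisms of the rationalization of $E_n$-operads*, arXiv:2003.02939.

[GK] T. Goodwillie, J. Klein, *Multiple disjunction for spaces of smooth embeddings*, J. Topol. 8 (2015).

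[GW] T. Goodwillie, M. Weiss, *Embeddings from the point of view of immersion theory II*, Geom. Topol. 3 (1999).

[Ir] D. Irikura, *Infinite-dimensionality of the rational homotopy groups of the space of long embeddings of codimension 2*, arXiv:2606.01903.

[KK1] M. Krannich, A. Kupers, *The Disc-structure space*, Forum Math. Pi 12 (2024).

[KK2] M. Krannich, A. Kupers, *∞-operadic foundations for embedding calculus*, arXiv:2409.10991.

[KnK] B. Knudsen, A. Kupers, *Embedding calculus and smooth structures*, Geom. Topol. 28 (2024).

[Ko] M. Kontsevich, *Feynman diagrams and low-dimensional topology*, First European Congress of Mathematics, Vol. II, Birkhäuser, 1994.

[KT] D. Kosanović, P. Teichner, *A space level light bulb theorem in all dimensions*, Comment. Math. Helv. (2024), arXiv:2105.13032.

[Lu] J. Lurie, *Higher Algebra*, 2017.

[LX] J. Lin, Y. Xie, *Configuration space integrals and formal smooth structures*, arXiv:2310.14156.

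[Wa1] T. Watanabe, *Some exotic nontrivial elements of the rational homotopy groups of $\mathrm{Diff}(S^4)$*, arXiv:1812.02448.

[Wa2] T. Watanabe, *Addendum to: Some exotic nontrivial elements of the rational homotopy groups of $\mathrm{Diff}(S^4)$ (homological interpretation)*, arXiv:2109.01609.

[We] M. Weiss, *Embeddings from the point of view of immersion theory I*, Geom. Topol. 3 (1999).

[Wi] T. Willwacher, *M. Kontsevich's graph complex and the Grothendieck–Teichmüller Lie algebra*, Invent. Math. 200 (2015).
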